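\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Muskat problem in the unit ball of $\dot H^{3/2}$]{Global well-posedness for the 2D stable Muskat problem in the unit ball of $\dot H^{3/2}$ and for almost obtuse interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 2D stable Muskat equation has a unique global solution for every $f_0\in H^{3/2}(\R)$ with $\|f_0\|_{\dot H^{3/2}}\le 1$, whatever its slope. This is a special case of a geometric criterion that allows arbitrarily large critical norms: it suffices that every arc of the initial interface lie in a fixed slight enlargement of the disc having its chord as a diameter. The proof rests on a maximum principle for triples of points of the interface.
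\end{abstract}

\maketitle

\section{Introduction}

The Muskat problem \cite{Mu} describes two immiscible fluids that fill a porous medium and move under gravity according to Darcy's law,
\[
u=-\nabla p-(0,\rho),\qquad \partial_t\rho+u\cdot\nabla\rho=0,\qquad \nabla\cdot u=0 .
\]
We work in the plane, with equal viscosities and no surface tension. The density takes one constant value on each side of a graph $y=f(t,x)$, and the heavier fluid lies below. With a suitable unit of time, $f$ solves (see \cite{CG})
\begin{equation}\label{M}\tag{$\mathcal M$}
\partial_t f=\frac1\pi\,\partial_x\,P.V.\!\int_\R \arctan\Big(\frac{f(t,x)-f(t,x-\alpha)}{\alpha}\Big)\,d\alpha,
\qquad f(0,\cdot)=f_0 .
\end{equation}
The linearization at $f=0$ is $\partial_tf+\Lambda f=0$, where $\Lambda=(-\partial_x^2)^{1/2}$. The equation is invariant under $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$, so the spaces $\dot W^{1,\infty}$, $\dot H^{3/2}$ and $\dot B^1_{\infty,\infty}$ are critical.

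Local well-posedness was obtained in $H^3$ in \cite{CG}, in $W^{2,p}$ in \cite{CGSV}, and in subcritical Sobolev spaces in \cite{Mat,AL,NP}. At the critical level, large data are treated in $H^{3/2}$ in \cite{AN}, in $C^1$ in \cite{CNX}, in $B^{1+1/p}_{p,1}$ in \cite{AMW}, and under a local condition on the slopes in \cite{XCCHN}. Solutions need not be global: some smooth graphs turn over \cite{CCFGL} and later lose their regularity \cite{CCFG}.

The known global results are of two kinds. Those of the first kind restrict the range of the slope. This is the case of the Wiener algebra theorems of \cite{CCGS,CCGRS}, of the small slope theorem of \cite{CGSV}, of the $\dot B^1_{\infty,1}$ theorem of \cite{Ng}, and of the weak solutions with monotone data of \cite{DLL}. Cameron \cite{Cam} proved global existence of classical solutions when
\begin{equation}\label{cameron}
(\sup f_0')\,(\sup -f_0')<1 .
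\end{equation}
Results of the second kind allow large slopes of both signs, but they are perturbative. C\'ordoba and Lazar \cite{CL} proved global well-posedness for $H^{5/2}$ data whose $\dot H^{3/2}$ semi-norm is small in terms of $\|f_0'\|_{L^\infty}$; see \cite{GL} for the 3D case. Alazard and Nguyen \cite{AN} then removed both the extra regularity and the dependence on the slope: there is $\varepsilon_0>0$ such that every $f_0\in H^{3/2}$ with $\|f_0\|_{\dot H^{3/2}}\le\varepsilon_0$ has a global solution. The constant comes from absorbing the nonlinear terms in an energy estimate, and to our knowledge no value has been given for it.

In this paper we prove that \eqref{M} is globally well-posed for $\|f_0\|_{\dot H^{3/2}}\le1$. We deduce this from a geometric criterion that contains both kinds of hypotheses, as well as many data that satisfy neither. By Thales' theorem, an arc lies in the disc having its chord as a diameter exactly when it has no acute inscribed angle. We show that the flow preserves this property, that it also preserves a slightly relaxed version of it, and that the relaxed version prevents singularities. The relaxation we can afford is tiny. However, a function of norm $N$ in $\dot H^{3/2}$ violates Thales' condition only by an amount of order $e^{-4\pi/N^2}$, and this is why we reach a threshold of order one.

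The proof uses no energy estimate. Its main tool is a maximum principle for triples of points. Nonlocal maximum principles for pairs of points are due to Kiselev, Nazarov and Volberg \cite{KNV}, and were brought to the Muskat equation in \cite{Cam}. The idea of following a scale-invariant quantity built from chords comes from Huisken's work on curve shortening \cite{Hu}, and our hypothesis is a quantitative form of Ahlfors' three point condition \cite{Ah}. Our bound on the slope starts from the identity used in \cite{CG2,Cam}.

Section \ref{s:main} states the results, and Section \ref{s:setting} collects the local theory and some estimates on functions. Section \ref{s:form} recasts the equation geometrically. The three point estimate is proved in Section \ref{s:three}. It leads to bounds in $\dot W^{1,\infty}$ in Section \ref{s:lip} and in $\dot C^{3/2}$ in Section \ref{s:holder}. The theorems are proved in Section \ref{s:proofs}.

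\section{Main results}\label{s:main}

A \emph{triple} on the graph of a continuous function $f$ is $Z=(z_1,z_2,z_3)$, where $z_i=(x_i,f(x_i))$ and $x_1<x_2<x_3$. We always write
\[
a=z_2-z_1,\qquad b=z_3-z_2,\qquad c=z_3-z_1,\qquad w=x_3-x_1 .
\]
The \emph{Thales defect} of $f$ is the scale-invariant quantity
\[
\Theta(f)=\sup_Z\frac{-a\cdot b}{|c|^2}\in[0,\infty].
\]
Thus $\Theta(f)\le\eps$ means that every triple satisfies
\begin{equation}\label{pyth}
|a|^2+|b|^2\le(1+2\eps)|c|^2,\qquad\text{or equivalently}\qquad
\Big|z_2-\frac{z_1+z_3}2\Big|\le\sqrt{1+4\eps}\;\frac{|c|}2 .
\end{equation}
We fix
\[
\eps_*=2\cdot10^{-7},
\]
and we use the solution class of \cite{AN},
\[
X(T)=\Big\{f\in C([0,T];H^{3/2}(\R)):\ \int_0^T\!\!\int_\R\frac{f_{xx}^2}{1+f_x^2}\,dx\,dt<\infty\Big\}.
\]

\begin{theorem}\label{t:main}
Let $f_0\in H^{3/2}(\R)$ satisfy $\Theta(f_0)<\eps_*$. Then \eqref{M} has a unique global solution that belongs to $X(T)$ for all $T>0$. This solution lies in $C((0,\infty);H^k)$ for every $k$, and both $\Theta(f(t))$ and $\|f_x(t)\|_{L^\infty}$ are nonincreasing on $(0,\infty)$. If $f_0\in H^s$ with $s>3/2$, then $f\in C([0,T];H^s)\cap L^2(0,T;H^{s+1/2})$ for all $T>0$.
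\end{theorem}

The next theorem gives a sufficient condition in terms of norms. As in \cite{CL,AN}, we set $\|f\|_{\dot H^s}=\|\Lambda^sf\|_{L^2}$. The Zygmund semi-norm is
\[
[f]_*=\sup_{x\in\R,\,h>0}\frac{|S_hf(x)|}h,\qquad S_hf(x)=2f(x)-f(x+h)-f(x-h).
\]

\begin{theorem}\label{t:ball}
The conclusions of Theorem \ref{t:main} hold for every $f_0\in H^{3/2}(\R)$ such that
\[
\|f_0\|_{\dot H^{3/2}}\le1 .
\]
More generally, they hold if $f_0\in H^{3/2}(\R)$ can be written as $g_1+g_2+g_3$, with $g_1\in H^{3/2}$, $g_2$ Lipschitz, $g_3$ continuous, and
\[
\|g_1\|_{\dot H^{3/2}}+\|g_2'\|_{L^\infty}+5\,[g_3]_*\le1 .
\]
\end{theorem}

\begin{remark}
If $p$ and $q$ are the slopes of $a$ and $b$, then $a\cdot b=(x_2-x_1)(x_3-x_2)(1+pq)$. Hence \eqref{cameron} implies $\Theta(f_0)=0$, and so does the case of equality in \eqref{cameron}. Theorem \ref{t:main} also applies if every arc stays within distance $10^{-7}|c|$ of its chord.

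For an example with no small norm, let $f_0\in H^{3/2}$ be nondecreasing on $(-\infty,0]$, equal to $H$ on $[0,W]$, and nonincreasing on $[W,\infty)$. A triple with $pq<0$ has $w\ge W$, so $\Theta(f_0)\le H^2/W^2$. The solution is therefore global when $W\ge2300H$, however steep the two edges are. Here $\sup f_0'$, $\sup-f_0'$, $\|f_0\|_{\dot H^{3/2}}$ and $[f_0]_*$ can all be arbitrarily large.
\end{remark}

\begin{remark}
Because of the turning solutions of \cite{CCFGL}, neither the constant $\eps_*$ nor the constant $1$ can be replaced by $+\infty$. We do not determine their optimal values. Our data have finite energy, so the non-decaying data of \cite{Cam,DLL} are not covered. We also make no claim that $\|f(t)\|_{\dot H^{3/2}}$ is monotone.
\end{remark}

Theorem \ref{t:main} follows from the \emph{a priori} estimates below. By a \emph{smooth solution} on $[0,T]$ we mean a solution in $C([0,T];H^5)$.

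\begin{theorem}\label{t:apriori}
Let $f$ be a smooth solution on $[0,T]$ with $\Theta(f_0)<\eps_*$ and $\|f_0'\|_{L^\infty}\le M$. Then $\Theta(f(t))$ and $\|f_x(t)\|_{L^\infty}$ are nonincreasing, and
\[
|f_x(t,x)-f_x(t,x')|\le C(M)\Big(\frac{|x-x'|}{t}\Big)^{1/2}\qquad(0<t\le T,\ \ x,x'\in\R).
\]
\end{theorem}

\section{Functional setting}\label{s:setting}

We use three published results on \eqref{M}.
\begin{enumerate}
\item[(A)] \cite[Theorem 1.1]{AN} For each $f_0\in H^{3/2}$ there is a solution in $X(T)$ for some $T>0$, and solutions in this class are unique.
\item[(B)] \cite{NP} For $s>3/2$ and $f_0\in H^s$ there is a unique solution in $C([0,T];H^s)\cap L^2(0,T;H^{s+1/2})$, where $T>0$ depends only on $s$ and on a bound for $\|f_0\|_{H^s}$. (The Rayleigh--Taylor condition required in \cite{NP} always holds for a graph when the viscosities are equal.)
\item[(C)] \cite[Theorem 1.2]{CGSV} Let $k\ge3$ be an integer and $T<\infty$. If $f$ is an $H^k$ solution on $[0,T)$ whose slope is bounded and has a modulus of continuity in $x$ independent of $t$, then $f$ stays bounded in $H^k$.
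\end{enumerate}

We now compare $\Theta$ with norms. Given a triple on the graph of $f$, set
\[
\lambda=\frac{x_2-x_1}w,\qquad\beta=\lambda(1-\lambda),\qquad
d(f)=\frac{f(x_2)-(1-\lambda)f(x_1)-\lambda f(x_3)}{w},
\]
and define $B_\eps(\lambda)=2(\beta+\eps)/\sqrt{1+4\eps}$.

\begin{lemma}\label{l:d}
If $|d(f)|\le B_\eps(\lambda)$, then $-a\cdot b\le\eps|c|^2$.
\end{lemma}

\begin{proof}
By scaling, assume $c=(1,m)$. With $d=d(f)$ we have $a=\lambda c+(0,d)$ and $b=(1-\lambda)c-(0,d)$. Minimizing over $m$ and using $(1-2\lambda)^2=1-4\beta$, we get
\[
a\cdot b+\eps|c|^2=(\beta+\eps)(1+m^2)+(1-2\lambda)md-d^2\ \ge\ \beta+\eps-\frac{(1+4\eps)d^2}{4(\beta+\eps)}\ \ge\ 0.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:norms}
Let $\eps=1.9\cdot10^{-7}$. Each of the quantities $\|g\|_{\dot H^{3/2}}$, $\|g'\|_{L^\infty}$ and $5[g]_*$ is an upper bound for $|d(g)|/B_\eps(\lambda)$.
\end{lemma}

\begin{proof}
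By scaling and symmetry, take $(x_1,x_2,x_3)=(0,\lambda,1)$ with $\lambda\le1/2$. First, $|d(g)|\le2\beta\|g'\|_{L^\infty}$, and $2\beta\le B_\eps(\lambda)$.

Next, $d(g)=\int g\,dm$, where $m=\sum m_i\delta_{x_i}$ and $(m_1,m_2,m_3)=(\lambda-1,1,-\lambda)$. The measure $m$ annihilates affine functions, and the kernel of $\Lambda^{-3}$ is $\frac1{2\pi}x^2\log|x|$ up to a quadratic polynomial. Therefore
\[
\|m\|_{\dot H^{-3/2}}^2=\frac1{2\pi}\sum_{i\ne j}m_im_j|x_i-x_j|^2\log|x_i-x_j|=\frac{\beta e(\lambda)}\pi,
\]
where $e(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$. By duality,
\begin{equation}\label{entropy}
|d(g)|\le\big(\beta e(\lambda)/\pi\big)^{1/2}\,\|g\|_{\dot H^{3/2}} .
\end{equation}
We have $B_\eps^2\ge4\beta(\beta+2\eps)/(1+4\eps)$ and $4\pi/(1+4\eps)>12.56$. Since $e(\lambda)\le\lambda(1-\log\lambda)$, it suffices to check that
\[
\lambda(1-\log\lambda)\le12.56\,(\beta+2\eps).
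\]
On $[10^{-3},1/2]$ we have $1-\log\lambda\le12.56(1-\lambda)$, by convexity and the values at the endpoints. For $\lambda\le10^{-3}$ we have $12.56\beta\ge12.54\lambda$, and
\[
\lambda(-\log\lambda-11.54)\le \exp(-12.54)<3.6\cdot10^{-6}<25.12\,\eps .
\]

Finally, let $[g]_*=1/5$, and expand $g$ minus its chord in the Faber--Schauder basis of $[0,1]$. The tent functions of generation $j\ge0$ have base $2^{-j}$ and slope at most $[g]_*/2$ in absolute value. So for every $n$,
\[
|d(g)|\le\frac1{10}\sum_{j\ge0}\min(\lambda,2^{-j-1})\le\frac{n\lambda+2^{-n}}{10}.
\]
This is at most $1.999(\beta+\eps)\le B_\eps(\lambda)$ if we take $n=19$ for $\lambda\le1/32$ and $n=5$ otherwise.
\end{proof}

\begin{lemma}\label{l:cont}
The map $\Theta$ is finite and continuous on $H^{3/2}(\R)$.
\end{lemma}

\begin{proof}
Let $f_n\to f$ in $H^{3/2}$ and $0<\eps<1/4$. Choose $g\in H^3$ with $\|f-g\|_{\dot H^{3/2}}<\eps$, and then $w_0>0$ such that $g'$ oscillates by at most $1$ on intervals of length $w_0$. For $w\le w_0$ and $n$ large, \eqref{entropy} shows that $|d(f)|$ and $|d(f_n)|$ are at most $\beta+\eps\le B_\eps(\lambda)$. By Lemma \ref{l:d}, these triples contribute at most $\eps$ to $\Theta(f)$ and $\Theta(f_n)$. On triples with $w\ge w_0$, the quotient $a\cdot b/|c|^2$ is bounded and converges uniformly, because $f$ is bounded and $f_n\to f$ uniformly.
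\end{proof}

\section{A geometric formulation of the stable Muskat equation}\label{s:form}

Let $f$ be a smooth solution, and write $z=(x,f(x))$, $z'=(x',f(x'))$. In \eqref{M}, put $x'=x-\alpha$ and differentiate in $x$ with $x'$ fixed. This gives the known form \cite{CG2,CGSV}
\begin{equation}\label{geo}
\partial_tf(x)=\frac1\pi\,P.V.\!\int_\R\frac{(-f_x(x),1)\cdot(z'-z)}{|z'-z|^2}\,dx' ,
\end{equation}
where the principal value is needed only at infinity. In words, the points of the interface attract each other through the planar Newtonian force, and the mass of an arc is the length of its horizontal projection.

\begin{lemma}\label{l:dt}
Let $G$ be a function on $(\R^2)^3$ that is smooth near a triple $Z$ on the graph of $f(t)$ and invariant under simultaneous translations. Suppose that $(x_1,x_2,x_3)\mapsto G(Z)$ has a critical point there. Then, with the $x_i$ fixed,
\begin{equation}\label{I}
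\partial_t\,G(Z)=\frac1\pi\int_\R I(x)\,dx,\qquad
I(x)=\sum_{i=1}^3\frac{\nabla_{z_i}G\cdot(z-z_i)}{|z-z_i|^2},\qquad z=(x,f(x)).
\end{equation}
\end{lemma}

\begin{proof}
At a critical point, $\nabla_{z_i}G=\partial_{y_i}G\,(-f_x(x_i),1)$. So \eqref{I} follows from \eqref{geo}. Since $\sum\nabla_{z_i}G=0$, we have $I=O(x^{-2})$ at infinity, and no principal value is needed.
\end{proof}

To measure angles other than the right angle, we define for $\tau\in\R$
\[
\langle\xi,\zeta\rangle=\xi\cdot\zeta+\tau(\xi_1\zeta_2-\xi_2\zeta_1),\qquad Q_\tau(Z)=-\frac{\langle a,b\rangle}{|c|^2}.
\]
Then $\Theta=\sup Q_0$ and $Q_{-\tau}=-\langle b,a\rangle/|c|^2$. If $p,q$ are the slopes of $a,b$, then
\begin{equation}\label{slopes}
\langle a,b\rangle=(x_2-x_1)(x_3-x_2)\big(1+pq+\tau(q-p)\big).
\end{equation}

\begin{lemma}\label{l:compact}
Let $f$ be a smooth solution on $[0,T]$, and let $\tau\in\R$, $\eps>0$. The set where $Q_\tau\ge\eps$ is a compact subset of $[0,T]\times\{x_1<x_2<x_3\}$.
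\end{lemma}

\begin{proof}
Since $f_x$ is uniformly continuous, \eqref{slopes} is positive when $w$ is small. So $w$ is bounded below on this set. Next, $Q_\tau\le C(Y^2/w^2+Y/w)$ with $Y=\max|f(t,x_i)|$. As $f\to0$ at infinity uniformly in $t$, the $x_i$ are bounded. Finally, \eqref{slopes} keeps $x_2-x_1$ and $x_3-x_2$ away from $0$.
\end{proof}

\section{A priori estimates for triples of points}\label{s:three}

The main estimate concerns a single graph and does not involve time.

\begin{prop}\label{p:three}
Let $g:\R\to\R$ be continuous, $\tau\in\R$ and $0<\eps\le\eps_*$. Assume that $Q_\tau\le\eps$ and $Q_{-\tau}\le\eps$ for all triples on the graph of $g$, and that $Q_\tau(Z)=\eps$ for one triple $Z$. Define $I$ by \eqref{I}, with $G=Q_\tau$ and $z=(x,g(x))$. Then the positive part of $I$ is integrable, and
\[
\int_\R I(x)\,dx<0
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $\tau=0$;
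\item[(ii)] $g$ is $M$-Lipschitz, $|\tau|\le\tau_0$ and $\eps\le\eps_1$, where $\eps_1\in(0,\eps_*]$ depends only on $M$ and $\tau_0$.
\end{enumerate}
\end{prop}

The proof occupies the rest of this section. By dilation and reflection we may assume
\[
|c|=1,\qquad \ell:=|a|\le|b| .
\]
We set
\[
K=1+2\eps,\qquad A=\sqrt{1+\tau^2+4\eps},\qquad r_i=|z-z_i|,\qquad k_i=r_i^{-2}.
\]
Since $Q_0$ is the average of $Q_\tau$ and $Q_{-\tau}$, all triples satisfy \eqref{pyth}. In particular $1/2\le|b|\le\sqrt K$.

\subsection{Decomposition of $I$}
Consider the quadratic polynomial
\[
F(z_1,z_2,z_3)=-\langle z_2-z_1,z_3-z_2\rangle-\eps|z_3-z_1|^2 .
\]
It is nonpositive on triples of the graph, taken in increasing or in decreasing order. At $Z$ it vanishes and has the same gradient as $Q_\tau$. Thus
\[
I=\sum_{i=1}^3D_ik_i,\qquad D_i=\nabla_{z_i}F(Z)\cdot(z-z_i).
\]
Expanding $F$ in each variable gives
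\begin{equation}\label{taylor}
F(z,z_2,z_3)=D_1-\eps r_1^2,\qquad F(z_1,z,z_3)=D_2+r_2^2,\qquad F(z_1,z_2,z)=D_3-\eps r_3^2 .
\end{equation}
Translation invariance and Euler's identity give $D_1+D_2+D_3=-2F(Z)=0$.

Let $a^\perp=(-a_2,a_1)$, and similarly for $b$ and $c$. The three gradients are
\[
\nabla_{z_1}F=b-\tau b^\perp+2\eps c,\qquad \nabla_{z_2}F=a-b+\tau c^\perp,\qquad \nabla_{z_3}F=-a-\tau a^\perp-2\eps c .
\]
Because $\langle a,b\rangle=-\eps$, their lengths are $A|b|$, $A$ and $A|a|$. Hence
\begin{equation}\label{size}
|D_1|\le A|b|\,r_1,\qquad|D_2|\le Ar_2,\qquad|D_3|\le A|a|\,r_3 .
\end{equation}
Also $\nabla_{z_2}F\cdot a=\ell^2+\eps$, so that $\ell\ge\eps/A$.

\smallskip
\emph{The outer arcs.} For $x>x_3$ we write
\begin{equation}\label{outer}
I=D_3\,(k_3-k_2)+(-D_1)(k_2-k_1).
\end{equation}
The hypothesis on $(z_1,z_2,z)$ gives $D_3\le\eps r_3^2$. By \eqref{taylor},
\[
D_1=|b|^2+\langle z-z_3,b\rangle+\eps(r_1^2-r_3^2),
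\]
and the hypothesis on $(z_2,z_3,z)$ gives $\langle z-z_3,b\rangle\ge-\eps r_2^2$. Therefore
\begin{equation}\label{signs}
D_3\le\eps r_3^2,\qquad-D_1\le\eps(r_2^2+r_3^2-r_1^2).
\end{equation}
The arc $x<x_1$ is handled in the same way, exchanging the indices $1$ and $3$.

\smallskip
\emph{The inner arcs.} For $x_2<x<x_3$, the three quantities
\[
X=-F(z_1,z,z_3),\qquad Y=\langle a,z-z_2\rangle+\eps r_1^2,\qquad Y'=\langle z-z_2,a\rangle+\eps r_1^2
\]
are nonnegative. They satisfy
\[
D_2=-X-r_2^2,\qquad D_3=\eps r_3^2-Y,\qquad Y+Y'=r_1^2-r_2^2-|a|^2+2\eps r_1^2 .
\]
Substituting in $I=D_2(k_2-k_1)+D_3(k_3-k_1)$, we obtain the identity
\begin{equation}\label{inner}
I=-X(k_2-k_1)-\frac{|a|^2+Y'+\eps r_3^2}{r_1^2}-\frac Y{r_3^2}+3\eps .
\end{equation}
Its mirror image gives, for $x_1<x<x_2$,
\begin{equation}\label{inner2}
I\le-X(k_2-k_3)-\frac{|b|^2}{r_3^2}+3\eps,\qquad X=-F(z_1,z,z_3)\ge0 .
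\end{equation}
We define the \emph{damping} $W\ge0$ by
\begin{equation}\label{W}
W=\frac{|b|^2}{r_3^2}\ \text{ on }(x_1,x_2),\qquad
W=\frac{\ell^2+Y'+\eps r_3^2}{r_1^2}\ \text{ on }(x_2,x_3),
\end{equation}
and by $W=0$ elsewhere. If $\eps$ were $0$, every term of $I$ would be nonpositive. For $\eps>0$ we must compare the errors with $W$.

\subsection{Estimate of the errors}
We claim that $I+W$ is bounded above by a nonnegative function whose integral is at most
\begin{equation}\label{errors}
\mathcal E:=A\eps\Big(27+5.1\log\frac{A^2}\eps\Big)+8\ell\sqrt\eps .
\end{equation}

Let $z_i,z_j$ be consecutive points of $Z$, with $z_j$ between $z_i$ and $z$ on the graph. Put $l=|z_i-z_j|\in[\ell,\sqrt K]$. By \eqref{pyth}, $r_j^2+l^2\le Kr_i^2$. We therefore have two cases:
\begin{align}
&\text{if }k_j\ge k_i,\quad\text{then}\quad k_j-k_i\le k_j\min(1,2l/r_j);\notag\\
&\text{if }k_j<k_i,\quad\text{then}\quad k_i-k_j\le2\eps k_j\quad\text{and}\quad r_j>l/\sqrt{2\eps}.\label{bad}
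\end{align}
Set $r_0=\min(1,\ell/\sqrt{2\eps})$. If a number $D$ satisfies $D\le K\eps r_j^2$ in the first case, and $D\ge-A\sqrt K\,r_j$ in the second, it follows that
\begin{equation}\label{rule}
D\,(k_j-k_i)\le\frac{2K^{3/2}A\eps}{\max(r_j,r_0)} .
\end{equation}

By \eqref{size} and \eqref{signs}, this rule applies to both terms of \eqref{outer}. For the second term we use that $-D_1\le\eps r_3^2\le K\eps r_2^2$ when $k_2\ge k_1$, and that $r_1<r_2$ otherwise.

Let $s=x-x_3$, so that $r_i\ge s$ for each $i$. Since $|k_j-k_i|\le l(r_i+r_j)k_ik_j$, \eqref{size} also bounds each term of \eqref{outer} by $2A|a||b|/s^2\le2\sqrt KA\ell/s^2$. Each term is thus dominated by a function with integral
\[
2K^{3/2}A\int_0^\infty\min\Big(\frac\eps{\max(s,r_0)},\frac\ell{s^2}\Big)ds\le2K^{3/2}A\eps\Big(2+\log\frac\ell{\eps r_0}\Big).
\]
The same bound holds for the two terms on $x<x_1$.

On $(x_2,x_3)$ we have $0\le X\le Ar_2$, so \eqref{rule} applies to $-X(k_2-k_1)$. This term contributes at most $2K^{3/2}A\eps(1+\log(1/r_0))$. On $(x_1,x_2)$ we have $r_2\le\sqrt K\ell<|b|/\sqrt{2\eps}$. Hence $k_2\ge k_3$ by \eqref{bad}, and the first term of \eqref{inner2} is nonpositive. The constant $3\eps$ contributes at most $3\eps$, because $w\le1$.

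Using $\ell\ge\eps/A$, both $\log(\ell/(\eps r_0))$ and $\log(1/r_0)$ are at most
\[
L=\log\big(A\sqrt{2/\eps}\,\big)+\frac{\ell}{A\sqrt{2\eps}} .
\]
The total is at most $10K^{3/2}A\eps(2+L)+3\eps\le\mathcal E$, which proves the claim. It remains to show that $\int W>\mathcal E$.

\subsection{Estimate of the damping in case (ii)}
Let $0<x-x_2<\ell/(2\sqrt{1+M^2})$. Then $x<x_3$ and $r_2\le\ell/2$, so $r_1\le3\ell/2$ and $r_3\ge1/4$. Hence $W\ge(1+\eps/\ell^2)/36$ on this interval, and
\[
\int W\,dx\ge\frac{\ell+\eps/\ell}{72\sqrt{1+M^2}}\ge\frac{\max(\ell,2\sqrt\eps)}{72\sqrt{1+M^2}} .
\]
This exceeds $\mathcal E$ when $\eps$ is small in terms of $M$ and $\tau_0$.

\subsection{Estimate of the damping in case (i)}
Now there is no bound on the slope, and nearly vertical arcs carry almost no mass. We use the fact that the graph has to turn between $z_1$ and $z_3$. For a vector $\xi$ with positive first component, let $\phi(\xi)\in(-\pi/2,\pi/2)$ be its angle with the horizontal. Since $\tau=0$, we have $a\cdot b=-\eps$ and $\ell^2+|b|^2=K$.

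Write $W=W_1+W_2$, where $W_2=\eps r_3^2/r_1^2$ on $(x_2,x_3)$ and $W_2=0$ elsewhere. By \eqref{pyth} and the definition of $Y'$,
\[
W_1\ge\frac{|b|^2}K\ \text{ on }(x_1,x_2),\qquad W_1\ge\frac{a\cdot(z-z_1)}{r_1^2}\ \text{ on }(x_2,x_3).
\]

\emph{Estimate of $W_1$.} The angle between $a$ and $c$ has cosine $\ell-\eps/\ell$. This is at most $1/\sqrt2$, because $\ell^2\le K/2$. So there is a first point $\bar z$ after $z_2$, with abscissa $\bar x\le x_3$, such that $\bar z-z_1$ makes an angle $\pi/4$ with $a$.

Let $R=|\bar z-z_1|$. By \eqref{pyth}, $r_1\le\sqrt KR$ on $(x_1,\bar x)$, and in particular $\ell\le\sqrt KR$. Hence
\[
W_1\ge\frac{|b|^2}{K}\cdot\frac{\ell}{\sqrt{2K}\,R}\qquad\text{on }(x_1,\bar x).
\]
We integrate this bound over $(x_1,\bar x)$, or the bound $W_1\ge|b|^2/K$ over $(x_1,x_2)$, and obtain
\[
\int W_1\,dx\ge\frac{|b|^2\ell}{\sqrt2\,K^{3/2}}\,\max\big(\cos\phi(\bar z-z_1),\,\cos\phi(a)\big).
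\]
The two angles differ by $\pi/4$, so one of them lies in $[-\pi/4,\pi/4]$. Therefore
\begin{equation}\label{W1}
\int W_1\,dx\ge\frac{|b|^2\ell}{2K^{3/2}}\ge
\begin{cases}0.499\,\ell&\text{if }\ell\le10^{-3},\\ 0.249\,\ell&\text{in all cases.}\end{cases}
\end{equation}

\emph{Estimate of $W_2$.} Assume $\ell\le10^{-3}$. Let $z_2+\xi$ be the first point after $z_2$ with $|\xi|=\ell$. On the arc between these two points, $r_1\le2\ell$ and $r_3\ge0.998$, so $W_2\ge0.249\,\eps/\ell^2$. At $z=z_2+\xi$, the inequalities $Y\ge0$ and $X\ge0$ give
\[
a\cdot\xi\ge-4\eps\ell^2,\qquad(b-a)\cdot\xi\ge\ell^2,\qquad\text{and hence}\qquad b\cdot\xi>0 .
\]
After replacing $g$ by $-g$ if necessary,
\[
\phi(a)-\phi(b)=\frac\pi2+\eta,\qquad\text{where }\ \sin\eta=\frac{\eps}{\ell|b|}.
\]
With $\eta_0=\arcsin(4\eps)$, we deduce
\[
\phi(\xi)\le\phi(b)+\frac\pi2\le\frac\pi2-\eta,\qquad
\phi(\xi)\ge\phi(a)-\frac\pi2-\eta_0\ge-\frac\pi2+\eta-\eta_0 .
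\]
Thus $\cos\phi(\xi)\ge\sin\eta-\eta_0\ge0.99\,\eps/\ell$. The arc has horizontal length at least $0.99\,\eps$, and so
\begin{equation}\label{W2}
\int W_2\,dx\ge0.24\,\eps^2/\ell^2 .
\end{equation}

\emph{Conclusion.} Here $A^2=1+4\eps$. The function $\eps^{1/3}(27+5.1\log(1/\eps))$ increases on $(0,\eps_*]$ and is less than $0.62$ at $\eps_*$. Hence
\[
\mathcal E\le0.65\,\eps^{2/3}+0.004\,\ell .
\]
If $\ell>10^{-3}$, then $0.245\,\ell>2\cdot10^{-4}>0.65\,\eps^{2/3}$, and \eqref{W1} suffices. If $\ell\le10^{-3}$, then \eqref{W1}, \eqref{W2} and the inequality of arithmetic and geometric means give
\[
\int W\,dx-0.004\,\ell\ge0.495\,\ell+0.24\,\frac{\eps^2}{\ell^2}\ge3\,(0.2475^2\cdot0.24)^{1/3}\eps^{2/3}>0.73\,\eps^{2/3}.
\]
In both cases $\int W>\mathcal E$. This proves Proposition \ref{p:three}. \qed

\section{A priori estimates in $\dot W^{1,\infty}$}\label{s:lip}

\begin{lemma}\label{l:lip}
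Let $f$ be a smooth solution with $\Theta(f(t))\le\eps_*$ for all $t\in[0,T]$. Then $\|f_x(t)\|_{L^\infty}$ is nonincreasing.
\end{lemma}

\begin{proof}
Since $f_x$ tends to $0$ at infinity, it suffices to show that $\partial_t|f_x|\le0$ at each point where $|f_x(t,\cdot)|$ attains a positive maximum $M$. By symmetry and translation, we may assume that this point of the graph is the origin and that $f_x=M=\tan\theta$ there. For $x>0$ and $z=(x,f(x))$, define $r=|z|$ and $\sigma\in[0,\pi)$ by
\[
r\cos\sigma=x\cos\theta+f(x)\sin\theta,\qquad n:=r\sin\sigma=x\sin\theta-f(x)\cos\theta .
\]
Because $|f_x|\le M$, we have $0\le n'(x)\le2$. Differentiating \eqref{geo} and using $f_{xx}(0)=0$, we get
\[
\partial_tf_x(0)=-\frac{1+M^2}\pi\,(J+\tilde J),\qquad J=\int_0^\infty\frac{\sin2\sigma}{r^2}\,dx,
\]
where $\tilde J$ is the same integral for the function $-f(-x)$. We prove that $J\ge0$; the same proof gives $\tilde J\ge0$.

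The claim is clear if $\sigma<\pi/4$ everywhere. Otherwise let $x_0$ be the first point where $\sigma=\pi/4$. The function $\sin^2\sigma/r$ tends to $0$ as $x\to0$, so it attains its maximum over $(0,x_0]$ at some point $\bar x$. After a dilation we may assume that this maximum equals $1$. Then
\[
\sin\sigma\le\sqrt r\ \text{ on }(0,x_0],\qquad r(x_0)\ge1/2 .
\]

Let $K=1+2\eps_*$. By \eqref{pyth}, $r\le\sqrt K\,r(\bar x)$ on $(0,\bar x)$. Hence
\[
\int_0^{\bar x}\frac{\sin2\sigma}{r^2}\,dx=\int_0^{\bar x}\frac{2n\cos\sigma}{r^3}\,dx
\ge\frac{\sqrt2}{K^{3/2}r(\bar x)^3}\int_0^{\bar x}\frac{nn'}2\,dx=\frac{\sqrt2}{4K^{3/2}}>0.35 .
\]

The integrand of $J$ is negative only where $\sigma>\pi/2$. At such a point $x>x_0$, so $r\ge r(x_0)/\sqrt K>0.49$. Choose a point $\hat z$ of the graph, between the origin and $x_0$, with $|\hat z|=1/2500$. Its angle $\hat\sigma$ satisfies $\sin\hat\sigma\le0.02$ and $\cos\hat\sigma\ge0.999$. The triple $(0,\hat z,z)$ gives $\hat z\cdot z\ge-\eps_*r^2$, that is,
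\[
\cos\sigma\cos\hat\sigma+\sin\sigma\sin\hat\sigma\ge-5\cdot10^{-4}\,r .
\]
So $|\cos\sigma|\le(0.02+5\cdot10^{-4}r)/0.999$, and
\[
-\sin2\sigma\le\min(1,2|\cos\sigma|)\le0.041+0.032\sqrt r .
\]
Since $r\ge\max(x,0.49)$, the negative part of the integrand has integral at most
\[
0.041\cdot\frac2{0.49}+0.032\cdot\frac3{0.7}<0.31 .
\]
Therefore $J>0$.
\end{proof}

\section{A priori estimates in $\dot C^{3/2}$}\label{s:holder}

Let $\mathcal S_M$ be the class of smooth solutions, on any interval $[0,T]$, that satisfy $\Theta(f(t))\le\eps_*$ and $\|f_x(t)\|_{L^\infty}\le M$ at all times. This class is invariant under scaling, under translation in $x$, and under $f\mapsto-f$. We first show that its elements are flat at scales much smaller than $t$.

\begin{lemma}\label{l:flat}
As $\delta\to0$,
\[
\sup\big\{|S_hf(t,x)|/h:\ f\in\mathcal S_M,\ x\in\R,\ 0<h\le\delta t\big\}\longrightarrow0 .
\]
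\end{lemma}

\begin{proof}
Let $E_\delta(\tau)\ge0$ be the supremum of $Q_\tau$ over all $f\in\mathcal S_M$, all $t>0$, and all triples on the graph of $f(t)$ with $w\le\delta t$. Let $E(\tau)=\lim_{\delta\to0}E_\delta(\tau)$. The symmetry $f\mapsto-f$ shows that $E_\delta$ is even. By \eqref{slopes}, $E$ is Lipschitz continuous. Also $E(0)\le\eps_*$.

\smallskip
\emph{Step 1.} We claim that $\eps=E(\tau)$ cannot be a positive number for which $(\tau,\eps,M)$ falls under case (i) or (ii) of Proposition \ref{p:three}.

Suppose that it is. Given a small $\kappa>0$, choose $\delta\le1$ with $E_\delta(\tau)\le\eps+\kappa^2$. Then choose $f\in\mathcal S_M$ having a triple with $w\le\kappa\delta t$ and $Q_\tau\ge\eps-\kappa^2$. For this solution, we maximize
\[
G=Q_\tau-\frac{\kappa w}{\delta t}
\]
over all times $t>0$ and all triples with $w\le\delta t$. The supremum is at least $\eps-2\kappa^2$, and it is attained by Lemma \ref{l:compact}. At the maximum,
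\[
w\le3\kappa\delta t,\qquad|Q_\tau-\eps|\le2\kappa^2,\qquad\partial_tQ_\tau\ge-\frac{\kappa w}{\delta t^2}.
\]

Rescale so that $|c|=1$ for the maximal triple, and translate the graph so that $z_2=0$. In the new variables $w\ge(1+M^2)^{-1/2}$, and so $t\ge\delta t\to\infty$ as $\kappa\to0$. Apply Lemma \ref{l:dt} to $G$, with the value of $t$ in the penalty frozen. The corresponding integrand $I_\kappa$ satisfies
\[
\liminf_{\kappa\to0}\int I_\kappa\,dx\ge0 .
\]

Along a subsequence, the graphs converge locally uniformly to the graph of an $M$-Lipschitz function $g$, and the maximal triples converge to some $Z$. All triples on this graph satisfy $Q_{\pm\tau}\le\eps$. Moreover $Q_\tau(Z)=\eps>0$, so the three points of $Z$ are distinct. Since $\kappa/(\delta t)\to0$, $I_\kappa$ converges almost everywhere to the function $I$ of Proposition \ref{p:three}.

Moving one point of the maximal triple slightly along the graph does not increase $G$. By Taylor's formula, $\nabla_{z_i}G\cdot(z-z_i)\le C|z-z_i|^2$ near $z_i$, uniformly in $\kappa$. Together with $\sum\nabla_{z_i}G=0$, this gives $I_\kappa\le C/(1+x^2)$. Fatou's lemma now yields $\int I\ge0$, which contradicts Proposition \ref{p:three}.

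\smallskip
\emph{Step 2.} By case (i), $E(0)=0$. By case (ii), on $[0,\tau_0]$ the continuous function $E$ takes no value in $(0,\eps_1]$. So it vanishes on $[0,\tau_0]$, and $\tau_0$ is arbitrary.

For the triple with abscissas $x-h,x,x+h$, we have $|a_1b_2-a_2b_1|=h|S_hf(x)|$. Hence, for $\tau>0$ and $2h\le\delta t$,
\[
\tau h|S_hf|\le a\cdot b+E_\delta(\tau)|c|^2\le(1+M^2)\big(1+4E_\delta(\tau)\big)h^2 .
\]
Let $\delta\to0$ and then $\tau\to\infty$.
\end{proof}

For $\varphi\in C^1(\R)$, summing over dyadic scales gives the elementary inequality
\begin{equation}\label{zyg}
\sup_{x\ne x'}\frac{|\varphi'(x)-\varphi'(x')|}{|x-x'|^{1/2}}\le3\sup_{x,\,h>0}\frac{|S_h\varphi(x)|}{h^{3/2}} .
\end{equation}

\begin{lemma}\label{l:holder}
There is a constant $C(M)$ such that $t^{1/2}h^{-3/2}|S_hf(t,x)|\le C(M)$ for all $f\in\mathcal S_M$, $t>0$, $h>0$ and $x\in\R$.
\end{lemma}

\begin{proof}
For each nonzero $f\in\mathcal S_M$, the supremum of this quantity is finite and attained. Suppose that it tends to infinity along a sequence $f_n$. By the symmetries, we may assume that it is attained at $(t,x,h)=(t_n,0,1)$, with $\mu_n:=S_1f_n(t_n,0)>0$. Since $\mu_n\le2M$, we have $t_n\to\infty$. Then $\mu_n\to0$ by Lemma \ref{l:flat}. Maximality in time gives
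\[
\partial_tS_1f_n(t_n,0)\ge-\frac{\mu_n}{2t_n}.
\]

From now on we work at time $t_n$, and we set
\[
\varphi_n(x)=\frac{f_n(x)-f_n(0)-xf_n'(0)}{\mu_n}.
\]
Then $|S_h\varphi_n|\le h^{3/2}$ and $S_1\varphi_n(0)=1$. By \eqref{zyg}, along a subsequence, $\varphi_n\to\varphi$ in $C^1_{loc}$ with $|\varphi(x)|\le2|x|^{3/2}$, and $f_n'(0)\to m$.

Let $(\gamma_{-1},\gamma_0,\gamma_1)=(-1,2,-1)$. By \eqref{geo},
\[
-\frac\pi{2t_n}\le\int_\R\sum_{i=-1}^1\gamma_i\,d_{i,n}\,k_{i,n}\,dx,
\]
where
\[
d_{i,n}=\varphi_n(x)-\varphi_n(i)-\varphi_n'(i)(x-i),\qquad k_{i,n}=\frac1{(x-i)^2+(f_n(x)-f_n(i))^2}.
\]
We have $|d_{i,n}|\le2|x-i|^{3/2}$. Maximality in $x$ gives $\sum\gamma_i\varphi_n'(i)=0$, so $\sum\gamma_id_{i,n}$ is a constant, bounded uniformly in $n$. Moreover $|k_{i,n}-k_{0,n}|\le C|x|^{-3}$ for $|x|\ge2$. The integrand is therefore bounded by $C\sum_i|x-i|^{-1/2}$ for $|x|\le2$, and by $C|x|^{-3/2}$ for $|x|\ge2$.

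Since $\mu_n\to0$, we have $k_{i,n}\to(1+m^2)^{-1}(x-i)^{-2}$. Dominated convergence gives
\[
0\le\int_\R\sum_{i=-1}^1\gamma_i\,\frac{\varphi(x)-\varphi(i)-\varphi'(i)(x-i)}{(x-i)^2}\,dx
=\int_\R\frac{S_1\varphi(s)-S_1\varphi(0)}{s^2}\,ds .
\]
To get the equality, truncate to $|x|\le R$ and put $s=x-i$ in each term; this shift costs $O(R^{-1/2})$.

But $S_1\varphi\le1=S_1\varphi(0)$, so $S_1\varphi\equiv1$. Then $\varphi$ grows quadratically along the integers, which contradicts $|\varphi(x)|\le2|x|^{3/2}$.
\end{proof}

\section{Proofs of Theorems \ref{t:main}, \ref{t:ball} and \ref{t:apriori}}\label{s:proofs}

\begin{proof}[Proof of Theorem \ref{t:apriori}]
By Lemma \ref{l:cont}, $\Theta(t):=\Theta(f(t))$ is continuous. Suppose that $\Theta(t_1)<\eps_*$ and $\Theta(t_2)>\Theta(t_1)$ for some $t_2>t_1$. Choose $\eps$ with
\[
\Theta(t_1)<\eps<\min(\Theta(t_2),\eps_*),
\]
and let $t$ be the first time after $t_1$ at which $\Theta(t)=\eps$. By Lemma \ref{l:compact}, some triple has $Q_0=\eps$ at time $t$, and $\partial_tQ_0\ge0$ there. This contradicts Lemma \ref{l:dt} and Proposition \ref{p:three}(i).

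Taking $t_1=0$ shows that $\Theta$ stays below $\eps_*$. The same argument then shows that $\Theta$ is nonincreasing. By Lemma \ref{l:lip}, $\|f_x(t)\|_{L^\infty}$ is nonincreasing too. Thus $f\in\mathcal S_M$, and the H\"older estimate follows from Lemma \ref{l:holder} and \eqref{zyg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $f\in X(T_0)$ be the local solution given by (A). By Lemma \ref{l:cont}, after reducing $T_0$ we have $\Theta(f(t))<\eps_*$ on $[0,T_0]$.

For almost every $t$, the function $\operatorname{arcsinh}f_x(t)$ belongs to $H^1\subset L^\infty$, and so $f(t)\in H^2$. Whenever $f(t)\in H^s$ with $s\ge2$, the solution given by (B) from time $t$ lies in the class of (A). It therefore coincides with $f$ for a short time, and $f(t')\in H^{s+1/2}$ for almost every $t'$ slightly larger than $t$. By iteration, for each integer $k\ge5$ there are arbitrarily small $t_0>0$ with $f(t_0)\in H^k$.

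Consider the maximal $H^k$ solution starting from $f(t_0)$, defined on $[t_0,T^*)$. By Theorem \ref{t:apriori}, its slope is bounded, and is H\"older continuous in $x$ uniformly on $[t_1,T^*)$ for each $t_1>t_0$. If $T^*$ were finite, (C) would keep the $H^k$ norm bounded, and (B) would extend the solution. Hence $T^*=\infty$.

By the uniqueness in (A), these solutions all continue $f$, and the resulting global solution is unique in $X(T)$ for each $T$. Since $k$ is arbitrary and $t_0$ is arbitrarily small, $f\in C((0,\infty);H^k)$ for all $k$, and Theorem \ref{t:apriori} gives the two monotonicity statements. If $f_0\in H^s$ with $s>3/2$, then (B) gives the stated regularity near $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ball}]
Let $\eps=1.9\cdot10^{-7}$. Since $d$ is linear, Lemma \ref{l:norms} gives $|d(f_0)|\le B_\eps(\lambda)$ for every triple. By Lemma \ref{l:d}, $\Theta(f_0)\le\eps<\eps_*$, and Theorem \ref{t:main} applies.
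\end{proof}

\end{document}
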